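# On the ideals of the group algebras of infinite linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an infinite commutative domain, $K$ a field and $n\ge 3$. We prove that every nonzero two-sided ideal of $K[\mathrm{PSL}_n(A)]$ contains a power of the augmentation ideal of a congruence root subgroup. Thus a representation of any dimension is either faithful for the group algebra or polynomial along congruence root subgroups.

We deduce that every nonzero ideal of $K[\mathrm{PSL}_n(\mathbb Z)]$ has finite codimension. For an infinite field $k$, the algebra $K[\mathrm{PSL}_n(k)]$ has exactly three ideals if and only if $k$ and $K$ have different characteristics. Over infinite fields, a single linear relation can also replace finite-dimensionality in the polynomiality theorem of Djament and Touzé for generic representations.

## Introduction

### Representations of infinite linear groups

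Let $A$ be an infinite **commutative domain** with field of fractions $k$, let $K$ be any field, and let $n\ge3$. We write $\mathrm{PSL}_n(A)$ for the image of $\mathrm{SL}_n(A)$ in $\mathrm{PGL}_n(k)$.

Finite-dimensional representations of linear groups over $A$ are very rigid [BT, Rap]. The same holds for *generic representations*, the objects of the category $\mathcal F(A,K)$ of functors from free $A$-modules of finite rank to $K$-vector spaces. Building on [DTV], Djament and Touzé [DT] describe the finitely generated functors with finite-dimensional values in terms of polynomial functors and of quotients of $A$. They regard the study of arbitrary functors, and of arbitrary representations of the groups, as out of reach in general.

When modules cannot be classified, one asks for their annihilators. We show that the polynomial behaviour found in finite dimension is forced as soon as the annihilator is nontrivial.

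Write $\mathrm{Aug}(H)$ for the augmentation ideal of $K[H]$. For an ideal $\mathfrak q$ of $A$, write $E_{ij}(\mathfrak q)$ for the group of elementary matrices $e_{ij}(\xi)$ with $\xi\in\mathfrak q$.

**Theorem 1** (proved in §4). *Let $\Gamma\subset\mathrm{GL}_n(k)$ be a group containing the congruence subgroup $\mathrm{SL}_n(A,\mathfrak a)$ of a nonzero ideal $\mathfrak a$. Let $I$ be a two-sided ideal of $K[\Gamma]$ containing a nonzero linear combination of pairwise non-proportional matrices. Then there are a nonzero ideal $\mathfrak q\subset\mathfrak a$ and an integer $N$ such that*
$$\mathrm{Aug}(E_{ij}(\mathfrak q))^N\subset I\qquad\text{for all } i\ne j.$$

The theorem applies in particular to the preimage of any nonzero ideal of $K[\mathrm{PSL}_n(A)]$. Its conclusion says that $\xi\mapsto e_{ij}(\xi)$ is, modulo $I$, a polynomial function on $\mathfrak q$ in the sense of Eilenberg and Mac Lane.

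### The finite codimension property

**Theorem 2** (§5.1). *If $A$ is a localization of the ring of integers of a number field, for example $\mathbb Z$, then every nonzero two-sided ideal of $K[\mathrm{PSL}_n(A)]$ has finite codimension.*

Applied to the ideal generated by the elements $\gamma-1$, for $\gamma$ in a normal subgroup, this recovers the normal subgroup theorem for these groups [Men, Mar]. It also shows that every infinite-dimensional irreducible representation, over any field, is faithful for the group algebra.

The closest earlier results that we know concern unitary representations. Bekka [Bek] classified the characters of $\mathrm{SL}_n(\mathbb Z)$. Boutonnet and Houdayer [BH] proved that weakly mixing unitary representations of higher rank lattices with trivial centre weakly contain the regular representation. Those results rely on positivity. We know of no earlier form of Theorem 2 for arbitrary ideals, even for $K=\mathbb C$.

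### Simplicity of the augmentation ideal

A problem going back to Kaplansky asks for which groups the augmentation ideal is the only nonzero proper ideal; see [BHPS]. For linear groups over locally finite fields, it belongs to a theory developed by Hartley and Zalesskii, mainly with coefficients of characteristic zero [HZ, Zal].

**Theorem 3** (§5.2).

1. *Suppose that $A$ contains a field whose characteristic differs from that of $K$. Then every faithful $K$-linear representation of the group $\mathrm{PSL}_n(A)$ is faithful for its group algebra.*
2. *Let $k$ be an infinite field. The augmentation ideal is the only nonzero proper ideal of $K[\mathrm{PSL}_n(k)]$ if and only if $\operatorname{char}k\ne\operatorname{char}K$.*

### Generic representations

**Theorem 4** (§5.3). *Let $F$ be a functor in $\mathcal F(A,K)$ generated by $F(A^r)$, and let $n\ge\max(3,2r)$. Suppose that there are pairwise non-proportional matrices $g_1,\dots,g_s\in\mathrm{GL}_n(A)$ such that $F(g_1),\dots,F(g_s)$ are linearly dependent.*

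1. *If $A$ is an infinite field, then $F$ is polynomial.*
2. *If $A$ is as in Theorem 2 and $F$ is finitely generated, then $F$ has finite-dimensional values.*

The hypothesis holds whenever $F(A^n)$ is finite-dimensional. So the first assertion removes the finiteness assumption from [DT, Théorème 11] for fields. The second shows that over number rings one relation brings a functor within the scope of [DT].

### Complements

Neither $\mathfrak q$ nor $N$ can be dropped from Theorem 1, as congruence quotients and tensor powers show. Theorem 2 fails for $n=2$, since $\mathrm{PSL}_2(\mathbb Z)$ has infinite proper quotients. We do not treat algebraic groups of other types.

### Methods used

We move the given relation into the big cell $U^-\,\mathrm{GL}_1\,\mathrm{GL}_{n-1}\,U$ and aim for a relation supported on $U^-U$. A classical difference argument [Sze] then finishes the proof. That last step is related to the study of invariant ideals in abelian group algebras [Ber, BE]. The passage to unipotent groups also has a counterpart in the work of Putman and Snowden on the Steinberg representation [PS].

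Over a field one could eliminate the Levi components by conjugating with the centre of the Levi subgroup. Over $\mathbb Z$ this centre is finite, and we use long words in $\mathrm{SL}_{n-1}$ instead. The letters of these words are separated by generic matrices, a device familiar from the theory of generalized identities [Mrt]. We first find an alphabet in which every letter is redundant. Redundancy then provides many sets of words, each spanning almost the whole space, on which the unipotent coefficients of the relation vary independently. A dimension count shows that this is impossible unless a relation on $U^-U$ exists.

### Organisation of the paper

Section 1 fixes notation. Section 2 contains the two reductions. Section 3, which makes no mention of the ideal $I$, develops the combinatorics of generic words. Section 4 proves Theorem 1, and Section 5 gives the applications.

## 1. Conventions, notation and reminders

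**Convention.** Throughout, $d=n-1\ge2$. For an abelian group $H$ written additively, $[h]$ denotes the basis element of $K[H]$ attached to $h$.

For a column vector $v$ and a row vector $w$ of size $d$, put
$$u^-(v)=\begin{pmatrix}1&0\\ v&1\end{pmatrix},\qquad u(w)=\begin{pmatrix}1&w\\0&1\end{pmatrix}.$$
We identify $a\in\mathrm{GL}_d$ with $\mathrm{diag}(1,a)$. Let $\mathfrak b$ be an ideal, and let $R$ be a quotient of the algebra of a group containing $u^-(\mathfrak b^d)$ and $u(\mathfrak b^d)$. Then $R$ is a module over the commutative algebra $K[\mathfrak b^d\times\mathfrak b^d]$ through
$$[v,w]\cdot y=u^-(v)\,y\,u(w).$$
For $a,b\in\mathrm{SL}_d$ belonging to the group and preserving $\mathfrak b^d$, we have
$$a\,([v,w]\cdot y)\,b=[av,wb]\cdot(ayb).\tag{1}$$

The congruence subgroups $\mathrm{SL}_m(A,\mathfrak a)$, for $\mathfrak a\neq0$, are Zariski dense in $\mathrm{SL}_m$, since $\mathfrak a$ is infinite.

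**Lemma 1.1.** *Let $\chi_1,\dots,\chi_s:\mathfrak a\to H$ be homomorphisms of abelian groups. Let $y_1,\dots,y_s$ be elements of a $K[H]$-module such that $\sum_j[\chi_j(\xi)]\,y_j=0$ for all $\xi\in\mathfrak a$. Then, for all $\xi_2,\dots,\xi_s\in\mathfrak a$,*
$$\prod_{j\ge2}\big([\chi_1(\xi_j)-\chi_j(\xi_j)]-1\big)\,y_1=0.$$

*Proof.* Write the relation at $\xi+\xi_s$, multiply it by $[-\chi_s(\xi_s)]$, and subtract the relation at $\xi$. This gives a relation of the same form with $s-1$ terms, in which $y_j$ is replaced by $([\chi_j(\xi_s)-\chi_s(\xi_s)]-1)y_j$. We conclude by induction. ∎

**Lemma 1.2.** *Let $K_0$ be a field and $H\to G$ a homomorphism of abelian groups with $G$ finite. Suppose that $H$ is finite, or that $H$ is free of finite rank and $|G|$ is invertible in $K_0$. If a finitely generated $K_0[H]$-module $M$ contains a free submodule of rank $e$, then*
$$\dim_{K_0}K_0[G]\otimes_{K_0[H]}M\ \ge\ e\,|G|.$$

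*Proof.* If $H$ is finite, $K_0[H]$ is self-injective, so the free submodule is a direct summand. In the other case, $K_0[H]$ is a domain and $M$ has rank at least $e$. By Nakayama's lemma, all its fibres have dimension at least $e$. The inequality follows because $K_0[G]$ is a product of fields. ∎

## 2. Two reductions

**Convention.** In §2 and §4, $\Gamma$, $\mathfrak a$ and $I$ are as in Theorem 1. We fix $x=\sum_{j=1}^sc_jg_j\in I$, where $s\ge1$, $c_j\in K^\times$, and the $g_j$ are pairwise non-proportional.

### 2.1. General position

**Lemma 2.1.** *We may assume that $g_1=1$ and that*
$$g_j=u^-(v_j)\,\mathrm{diag}(\delta_j,l_j)\,u(w_j),$$
*where the $v_j\in k^d$ are pairwise distinct and the $l_j\in\mathrm{GL}_d(k)$ are pairwise non-proportional.*

*Proof.* Multiplying by $g_1^{-1}$ gives $g_1=1$. We now conjugate by an element of $\mathrm{SL}_n(A,\mathfrak a)$. By density, it suffices to check that each condition defines a nonempty open set of conjugating elements $\gamma\in\mathrm{SL}_n$.

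The decomposition exists when the upper left entry is nonzero, which holds for generic $\gamma$. We have $v_i\neq v_j$ when the first columns are non-proportional. This also holds generically, since $g_j^{-1}g_i$ is not scalar.

Finally, $l_j^{-1}$ is the lower right $d\times d$ block of $g_j^{-1}$. Suppose that $l_i$ and $l_j$ are proportional for generic $\gamma$, with $i\ne j$. Then for some scalar $\zeta(\gamma)$, the conjugate of $g_i^{-1}-\zeta(\gamma)g_j^{-1}$ has zero lower right block. This matrix therefore has rank at most $2<n$, so $\zeta(\gamma)$ takes only finitely many values. By irreducibility of $\mathrm{SL}_n$, one value $\zeta$ works for all $\gamma$. A matrix all of whose conjugates have zero lower right block is zero. So $g_i^{-1}=\zeta g_j^{-1}$, a contradiction. ∎

### 2.2. Relations between opposite unipotent groups

**Proposition 2.2.** *Suppose that a nonzero element of $K[\mathfrak a^d\times\mathfrak a^d]$ annihilates $1\in K[\Gamma]/I$. Then $I$ contains $\mathrm{Aug}(E_{23}(\mathfrak q))^N$ for some $N$ and some nonzero ideal $\mathfrak q\subset\mathfrak a$.*

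*Proof.* By (1), the annihilator $J$ of $1$ is stable under $[v,w]\mapsto[av,wa^{-1}]$ for $a\in\mathrm{SL}_d(A,\mathfrak a)$. Take a nonzero element $\sum_p f_p[v'_p,w'_p]$ of $J$, with distinct terms and $f_p\neq0$. Let $\alpha_p$ be the second coordinate of $v'_p$ and $\beta_p$ the first coordinate of $w'_p$. After applying a suitable $a$, we may assume by density that the pairs $(\alpha_p,\beta_p)$ are distinct.

Let $\varepsilon_1$ be the first basis column and $\varepsilon_2^*$ the second basis row. The element $a=e_{12}(\xi)$ of $\mathrm{SL}_d$ multiplies the $p$-th term by $[\xi\alpha_p\varepsilon_1,-\xi\beta_p\varepsilon_2^*]$. Lemma 1.1, applied modulo $J$, gives
$$\prod_{p\ge2}\big([\xi_p(\alpha_1-\alpha_p)\varepsilon_1,\ -\xi_p(\beta_1-\beta_p)\varepsilon_2^*]-1\big)\in J\qquad(\xi_p\in\mathfrak a).$$
As $\mathfrak a$ is infinite, the $\xi_p$ can be chosen so that no two terms in the expansion of this product coincide.

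In $\mathrm{SL}_n$ we have $u^-(\alpha\varepsilon_1)=e_{21}(\alpha)$ and $u(\beta\varepsilon_2^*)=e_{13}(\beta)$. Hence $I$ contains a nonzero element
$$\sum_{p}f'_p\,e_{21}(\alpha'_p)\,e_{13}(\beta'_p),$$
with $f'_p\ne0$ and distinct pairs $(\alpha'_p,\beta'_p)\in\mathfrak a^2$. Choose $\lambda,\mu\in A$ such that the elements $\theta_p=\lambda\beta'_p-\mu\alpha'_p$ are distinct. Conjugation by $e_{21}(\xi\lambda)e_{13}(\xi\mu)$ multiplies the $p$-th term by $e_{23}(\xi\theta_p)$. A second application of Lemma 1.1 gives
$$\prod_{p\ge2}\big(e_{23}(\xi_p(\theta_1-\theta_p))-1\big)\in I\qquad(\xi_p\in\mathfrak a).$$
We may therefore take $\mathfrak q=\mathfrak a\prod_{p\ge2}(\theta_1-\theta_p)$. ∎

## 3. Generic words

**Convention.** Let $\mathcal P=k[X_1,X_2,\dots]$, and let $\mathfrak m$ be the ideal of polynomials without constant term. Put $\Lambda=\mathrm{SL}_d(\mathcal P,\mathfrak m)$. This group is normalized by $\mathrm{GL}_d(k)$.

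### 3.1. Fresh elements

By Gaussian elimination, there is a product of elementary matrices, with distinct variables as entries, which takes every element of $\mathrm{SL}_d(k)$ as a value. A *fresh element* is a copy $m\in\Lambda$ of this product, written in variables that occur in none of the finitely many objects chosen before it.

No affine hyperplane of $M_d(k)$ contains $\mathrm{SL}_d(k)$. Hence each of the matrices $m$, $m-1$ and $lm$, for $l\in\mathrm{GL}_d(k)$, has $k$-linearly independent entries.

**Lemma 3.1.**

1. *Let $k_0$ be the field generated over $k$ by some of the variables. Let $n_1,\dots,n_r\in M_d(\mathcal P)$ involve pairwise disjoint sets of other variables, and suppose that each has $k$-linearly independent entries. Then the map*
$$z_0\otimes\dots\otimes z_r\mapsto z_0\,n_1\,z_1\cdots n_r\,z_r$$
*is injective on the tensor power $M_d(k_0)^{\otimes(r+1)}$ over $k_0$.*
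2. *Let $l,l'\in\mathrm{GL}_d(k)$ be equal or non-proportional. Then distinct matrices in $\Lambda l\cup\Lambda l'$ are non-proportional.*

*Proof.* The products of one entry from each $n_i$ are linearly independent over $k_0$. Their coefficients in the entries of the image are exactly the coordinates of the tensor. This proves the first assertion.

For the second, a ratio $\zeta$ satisfies $\zeta^d\in k$, so $\zeta\in k$. Setting the variables to zero gives $\zeta=1$. ∎

### 3.2. Separation of the terms of a relation

**Proposition 3.2.** *Let $l_1,\dots,l_s\in\mathrm{GL}_d(k)$ be pairwise non-proportional, and fix an index $j_0$. There is a finite nonempty family $(a_y,b_y)_{y\in Y}$ in $\Lambda\times\Lambda$ such that the map $y\mapsto a_yl_jb_y$ is injective for $j=j_0$ and takes at most $|Y|/s$ values for each $j\ne j_0$.*

*Proof.* We treat the indices $j\ne j_0$ one at a time. At each stage, the map takes at most $|Y|/s$ values for the treated indices and is injective for all the others. We start from the single pair $(1,1)$.

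To treat $j$, put $z_y=a_yl_jb_y$. Choose fresh elements $m_1,\dots,m_{s-1}$ and put $n_i=l_j^{-1}m_i$. The new index set is $Y'=\{1,\dots,s\}\times Y^s$. To $(\kappa,y_1,\dots,y_s)$ we attach
$$a'=z_{y_1}n_1\cdots z_{y_{\kappa-1}}n_{\kappa-1}\,a_{y_\kappa},\qquad b'=b_{y_\kappa}\,n_\kappa z_{y_{\kappa+1}}\cdots n_{s-1}z_{y_s}.$$
Both belong to $\Lambda$. For every index $i$, the matrix $a'l_ib'$ is obtained from the word $z_{y_1}n_1z_{y_2}\cdots n_{s-1}z_{y_s}$ by replacing its $\kappa$-th letter with $a_{y_\kappa}l_ib_{y_\kappa}$.

- For $i=j$, the result does not depend on $\kappa$. It takes at most $|Y|^s=|Y'|/s$ values.
- For an index $i$ treated earlier, it takes at most $s\cdot|Y|^{s-1}\cdot|Y|/s=|Y'|/s$ values.
- For any other $i$, Lemma 3.1 shows that the matrix determines its letters. The position $\kappa$ is the only one whose letter lies in $\Lambda l_i$. Injectivity at the previous stage then determines $y_1,\dots,y_s$. ∎

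### 3.3. Redundant families

Let $S$ be a finite nonempty set. A family of vectors $(y(\omega))_{\omega\in S^r}$ is *redundant* if, for every word $\omega$ and every position $\kappa$, the vector $y(\omega)$ lies in the span of the $y(\omega')$ with $\omega'$ differing from $\omega$ exactly at $\kappa$.

Given $s$ such families $y_1,\dots,y_s$ and a subset $\Omega\subset S^r$, write
$$V(\Omega)=\bigoplus_{j=1}^s\operatorname{span}\{y_j(\omega):\omega\in\Omega\},\qquad V=V(S^r),$$
the direct sum being external.

**Lemma 3.3.** *Let $t\ge1$ and $\varepsilon>0$. Choose $r_0\geq1$ with $(1-1/|S|)^{r_0}\le\varepsilon/t$. Put $r=tr_0$, and divide the positions into blocks $B_1,\dots,B_t$ of size $r_0$. For any redundant families $y_1,\dots,y_s$, there are a word $\sigma\in S^r$ and subsets $\Omega_1,\dots,\Omega_t\subset S^r$ such that:*

1. *$\dim V/V(\Omega_i)\le\varepsilon\dim V$ for all $i$;*
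2. *a word of $\Omega_i$ differs from $\sigma$ at every position of $B_i$, and agrees with $\sigma$ at some position of each block $B_{i'}$ with $i'>i$.*

*Proof.* We construct sets $S^r=N_t\supset N_{t-1}\supset\dots\supset N_0$. Membership in $N_i$ will depend only on the positions in the blocks after $B_i$.

Given $N_i$, we choose the letters $\sigma_\kappa$, for $\kappa\in B_i$, one at a time. Let $Y$ be the set of words of $N_i$ that agree with $\sigma$ at some position of $B_i$ already treated. At the next position $\kappa$, the $|S|$ sets $\{\omega\in N_i:\omega_\kappa=z\}$, for $z\in S$, cover $N_i$. One of them therefore spans at least a fraction $1/|S|$ of the dimension of $V(N_i)/V(Y)$. We take the corresponding letter as $\sigma_\kappa$.

Let $N_{i-1}$ be the final set $Y$. Then
$$\dim V(N_i)/V(N_{i-1})\le(\varepsilon/t)\dim V.$$

Put $\Omega_i=N_i\setminus N_{i-1}$. The second assertion holds by construction. Suppose that a word of $N_i$ agrees with $\sigma$ at a position of $B_i$. Redundancy at that position expresses its vectors through words of $N_i$ having fewer agreements in $B_i$. By induction, $V(\Omega_i)=V(N_i)$, which gives the first assertion. ∎

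### 3.4. An obstruction

Fix a finite nonempty set $S\subset\Lambda$ and distinct vectors $v_1,\dots,v_s\in k^d$. Given fresh elements $m_1,\dots,m_r$, put, for $\omega\in S^r$,
$$\tau_\omega=\omega_1m_1\omega_2\cdots m_{r-1}\omega_r,\qquad h_{\omega j}=\tau_\omega(m_r-1)v_j\in\mathfrak m^d.$$
Let $H$ be the additive group generated by the $h_{\omega j}$. It is free of finite rank if $\operatorname{char}k=0$, and finite otherwise. Its elements vanish when the variables of $m_r$ are set to zero.

**Definition 3.4.** A *configuration of length $r$* consists of fresh elements $m_1,\dots,m_r$, an extension field $K_0$ of $K$, and elements $y_j(\omega)$ of a $K_0[H]$-module, not all zero, with the following properties.

- **(C1)** Each family $y_j$ is redundant over $K_0$.
- **(C2)** If $V_j$ is the $K_0$-span of the family $y_j$, the natural map from $K_0[H]\otimes_{K_0}V_j$ to the module is injective.
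- **(C3)** For each $\omega$, we have $\sum_jc_{\omega j}[h_{\omega j}]\,y_j(\omega)=0$ for some $c_{\omega j}\in K_0^\times$.

**Proposition 3.5.** *There is an integer $r$, depending only on $S$, the $v_j$ and $K$, for which no configuration of length $r$ exists.*

*Proof.* **Choice of $r$.** Let $B$ be the ring generated by the entries of the elements of $S$ and of the $v_j$. It is a finitely generated domain. The elements of $S$ are pairwise non-proportional by Lemma 3.1.

After inverting one nonzero element of $B$ and reducing modulo a maximal ideal, we obtain a homomorphism $z\mapsto\bar z$ from $B$ to a finite field $\mathbb F_q$ such that:

- the reductions of the elements of $S$ are pairwise non-proportional;
- the $\bar v_j$ are distinct;
- $q$ is invertible in $K$ if $\operatorname{char}k=0$.

Enlarging the finite field, we may assume that $q>|S|+s^2$. Put $\varepsilon=1/(2s)$, choose $t$ with $(1-1/q)^t<\varepsilon$, and let $r$ be given by Lemma 3.3.

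Suppose that a configuration of length $r$ exists. Put $V=\bigoplus_jV_j$ and $D=\dim V>0$. Take $\sigma$ and the $\Omega_i$ from Lemma 3.3.

**A finite quotient of $H$.** A vector space over $\mathbb F_q$ is not a union of at most $q$ proper subspaces. We can therefore choose a linear form $\lambda$ on $\mathbb F_q^d$ separating the $\bar v_j$. Likewise we can choose linear forms $\lambda_{i\kappa}$ on $M_d(\mathbb F_q)$ such that, for $z\in S$,
$$\lambda_{i\kappa}(\bar z)=0\iff\kappa\in B_i\text{ and }z=\sigma_\kappa.$$

By Lemma 3.1, with $v_j$ viewed as a matrix having at most one nonzero column, the rule
$$h_{\omega j}\mapsto\omega_1\otimes\dots\otimes\omega_r\otimes v_j$$
defines a homomorphism from $H$ to the free $B$-module $M_d(B)^{\otimes r}\otimes_BB^d$. Hence there is a homomorphism $\mu=(\mu_1,\dots,\mu_t):H\to\mathbb F_q^t$ with
$$\mu_i(h_{\omega j})=\lambda(\bar v_j)\prod_{\kappa=1}^r\lambda_{i\kappa}(\bar\omega_\kappa).$$
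For $\omega\in\Omega_i$, the second assertion of Lemma 3.3 gives:
$$\mu_{i'}(h_{\omega j})=0\ \text{ for } i'>i,\qquad\text{and the }\mu_i(h_{\omega j}),\ 1\le j\le s,\text{ are distinct.}\tag{2}$$

**An upper bound.** View $\mathbb F_q^i$ as the first $i$ coordinates of $\mathbb F_q^t$. Let $M_i$ be the quotient of $K_0[\mathbb F_q^i]\otimes V$ by the submodule generated by the elements
$$\rho_\omega=\sum_jc_{\omega j}[\mu(h_{\omega j})]\otimes y_j(\omega),\qquad\omega\in\Omega_1\cup\dots\cup\Omega_i.$$
This makes sense by (2). We have $M_0=V$ and
$$M_i=(K_0[\mathbb F_q]\otimes M_{i-1})/Q_i,$$
where $Q_i$ is generated by the $\rho_\omega$ with $\omega\in\Omega_i$.

Taking the coefficient of $[0]$ defines a $K_0[\mathbb F_q^{i-1}]$-linear map $Q_i\to M_{i-1}$. For $\omega\in\Omega_i$, translate $\rho_\omega$ by $-\mu_i(h_{\omega j})$ in the last coordinate. By (2), the coefficient of $[0]$ in the result is a unit multiple of $y_j(\omega)$. So the image of our map contains the image of $K_0[\mathbb F_q^{i-1}]\otimes V(\Omega_i)$. Consequently
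$$\dim Q_i\ge\dim M_{i-1}-q^{i-1}\varepsilon D.$$
The numbers $a_i=\dim M_i/(q^iD)$ therefore satisfy
$$a_0=1,\qquad a_i\le(1-1/q)\,a_{i-1}+\varepsilon/q.$$
It follows that $a_t\le(1-1/q)^t+\varepsilon<1/s$.

**A lower bound.** Let $M$ be the $K_0[H]$-module generated by all the $y_j(\omega)$. By (C2), it contains a free submodule of rank $\max_j\dim V_j\ge D/s$. By (C3), the module $K_0[\mathbb F_q^t]\otimes_{K_0[H]}M$ is a quotient of $M_t$. Lemma 1.2 gives $a_t\ge1/s$, a contradiction. ∎

## 4. Proof of the main theorem

**Convention.** We assume that $x$ is as in Lemma 2.1. We also assume that $K$ is algebraically closed. This is harmless, since for an extension $K'$ of $K$ we have $(I\otimes K')\cap K[\Gamma]=I$.

### 4.1. The generic relation

The group $\Delta=\mathrm{SL}_n(\mathcal P,\mathfrak m)$ is normalized by $\Gamma$. Let $R$ be the quotient of $K[\Delta\Gamma]$ by the two-sided ideal generated by $x$. It is a module over $C=K[\mathfrak m^d\times\mathfrak m^d]$.

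**Proposition 4.1.** *A nonzero element of $C$ annihilates $1\in R$.*

*Proof of Theorem 1, assuming Proposition 4.1.* The proposition provides an identity
$$\sum f_{v,w}\,u^-(v)u(w)=\sum_i b_i\,\gamma_i\,x\,\gamma'_i,$$
with nonzero left-hand side, $b_i\in K$ and $\gamma_i,\gamma_i'\in\Delta\Gamma$. Only finitely many elements of $\Delta$ are involved.

Choose a nonzero $c\in A$ whose products with all the coefficients of their nonconstant monomials lie in $\mathfrak a$. Substituting elements of $cA$ for the variables sends these elements of $\Delta$ into $\mathrm{SL}_n(A,\mathfrak a)$ and fixes $\Gamma$. Since $A$ is infinite, we can choose the substitution so that the pairs $(v,w)$ remain distinct.

Proposition 2.2 now gives the conclusion for $E_{23}$. Conjugating $\Gamma$ and $I$ by permutation matrices gives it for every $E_{ij}$. Finally, we intersect the resulting ideals $\mathfrak q$ and take the largest $N$. ∎

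In the rest of §4, **we suppose that no nonzero element of $C$ annihilates $1$.** We shall construct configurations of every length, contradicting Proposition 3.5.

For $\tau\in\Lambda$, put
$$g_j(\tau)=u^-(v_j)\,\mathrm{diag}(\delta_j,\tau l_j)\,u(w_j)\in\Delta g_j.$$
In particular $g_1(\tau)=\tau$. For $a,b\in\Lambda$, we have
$$a\,g_j(\tau)\,b=[(a-1)v_j,\ w_j(b-1)]\cdot g_j(a\tau\,l_jbl_j^{-1}).\tag{3}$$
The relation $axb=0$ in $R$ becomes
$$\sum_jc_j\,[(a-1)v_j,\ w_j(b-1)]\cdot g_j(al_jbl_j^{-1})=0.\tag{4}$$

### 4.2. A redundant alphabet

We define a field $L$ and an $L$-vector space $W$ as follows.

*If $\operatorname{char}k=0$*, the ring $C$ is a domain. Let $L$ be its field of fractions, and put $W=L\otimes_CR$.

*If $\operatorname{char}k>0$*, the group $\mathfrak m^d$ is the directed union of its finite subgroups $Q$. Put
$$N_Q^-=\sum_{v\in Q}u^-(v),\qquad N_Q^+=\sum_{w\in Q}u(w).$$
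Let $R'$ be the quotient of $R$ by the subspace of elements killed on the right by some $N_Q^+$. Let $W$ be the quotient of $R'$ by the subspace of elements killed on the left by some $N_Q^-$. Put $L=K$. The group $u(\mathfrak m^d)$ acts trivially on the right of $R'$, and $\mathfrak m^d\times\mathfrak m^d$ acts trivially on $W$.

In both cases, (1) shows that the maps $y\mapsto ayb$, for $a,b\in\Lambda$, induce semilinear automorphisms of $W$. The elements $[v,w]$ act on $W$ as nonzero scalars. So by (3), linear dependence of a family $(g_j(\tau))_{\tau\in X}$ in $W$ is unchanged when $X$ is replaced by $aXb$.

**Lemma 4.2.** *There is a finite nonempty set $S\subset\Lambda$ such that, for every $j$, every $z\in S$ and all $a,b\in\Lambda$, the vector $g_j(azb)\in W$ lies in the span of the $g_j(az'b)$ with $z'\in S\setminus\{z\}$.*

*Proof.* Fix $j_0$ and take the family given by Proposition 3.2. By (4), the vectors $g_{j_0}(a_yl_{j_0}b_yl_{j_0}^{-1})$ lie in the span of at most $(s-1)|Y|/s$ vectors. They are indexed by $|Y|$ distinct elements of $\Lambda$, so they form a dependent family.

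Let $S_{j_0}\subset\Lambda$ index a minimal dependent subfamily. Each member of this subfamily is in the span of the others. The same remains true after replacing $S_{j_0}$ by $aS_{j_0}b$.

The product set $S=S_1S_2\cdots S_s$ has the required property: for the index $j$, vary only the factor taken from $S_j$. ∎

Fix this set $S$, an integer $r\ge1$ and fresh elements $m_1,\dots,m_{r-1}$. By Lemma 4.2, each family $(g_j(\tau_\omega))_{\omega\in S^r}$ is redundant in $W$.

For a set $T$ of variables, let $\mathfrak m_T$ consist of the elements of $\mathfrak m$ involving only those variables. If the last fresh element $m_r$ uses no variable of $T$, then
$$H\cap\mathfrak m_T^d=0.\tag{5}$$
For any choice of $m_r$, equation (4) with $a=\tau_\omega m_r$ and $b=1$ reads
$$\sum_jc_j\,[(\tau_\omega-1)v_j+h_{\omega j},\,0]\cdot g_j(\tau_\omega m_r)=0.\tag{6}$$

### 4.3. Case of characteristic zero

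Choose a finite set $T$ of variables containing those of the $\tau_\omega$. We take it large enough that, for each $j$, the space of $L$-linear relations among the $g_j(\tau_\omega)$ has a basis with coordinates in
$$K_0=\operatorname{Frac}K[\mathfrak m_T^d\times\mathfrak m^d]\subset L.$$
Choose $m_r$ fresh, using no variable of $T$. Put $y_j(\omega)=g_j(\tau_\omega m_r)\in W$.

Right multiplication by $b=l_j^{-1}m_rl_j$ sends $g_j(\tau_\omega)$ to $y_j(\omega)$, up to a scalar independent of $\omega$. It is semilinear for the automorphism $[v,w]\mapsto[v,wb]$, which preserves $K_0$. So the family $y_j$ is redundant over $L$, and its space of relations has a basis defined over $K_0$.

This gives (C1), and shows that $L\otimes_{K_0}V_j\to W$ is injective. By (5), the ring $K_0[H]$ embeds in $L$ through $[h]\mapsto[h,0]$. This gives (C2). Equation (6) gives (C3), with $c_{\omega j}=c_j[(\tau_\omega-1)v_j,0]$.

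Finally, $1\ne0$ in $W$ by our assumption, so $y_1(\omega)\ne0$. We have constructed a configuration of length $r$.

### 4.4. Case of positive characteristic

The algebra $C^-=K[\mathfrak m^d]$ acts on the left of $R'$ through $u^-$. No nonzero element $\nu\in C^-$ annihilates $1\in R'$, since otherwise some $\nu\otimes N_Q^+\in C$ would annihilate $1\in R$.

The redundancy of the families $(g_j(\tau_\omega))$ in $W$ amounts to finitely many linear relations. They all hold in $R'$ after left multiplication by a suitable $N_Q^-$. We take $Q$ large enough to contain every $(\tau_\omega-1)v_j$.

Among the nonzero multiples $\nu\in C^-$ of $N_Q^-$, choose one that minimizes
$$\sum_j\dim_K\operatorname{span}\{\nu\,g_j(\tau_\omega):\omega\in S^r\},$$
the spans being taken in $R'$. Let $T$ be a finite set of variables containing those of $\nu$. Choose $m_r$ fresh, using no variable of $T$. Put
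$$K_0=K,\qquad y_j(\omega)=\nu\,g_j(\tau_\omega m_r)\in R'.$$

By (3), right multiplication by $l_j^{-1}m_rl_j$ is a $C^-$-linear automorphism of $R'$ sending $\nu g_j(\tau_\omega)$ to $y_j(\omega)$. This proves (C1). Moreover $y_1(\omega)=\nu\,\tau_\omega m_r$ is nonzero.

We have $\nu[v]=\nu$ for $v\in Q$. So multiplying (6) by $\nu$ gives (C3), with $c_{\omega j}=c_j$.

Suppose that (C2) fails for some $j$. The kernel of $K[H]\otimes V_j\to R'$ is then a nonzero finite-dimensional representation of the finite abelian group $H$. As $K$ is algebraically closed, it contains a common eigenvector. The common eigenspaces of $H$ in $K[H]$ are lines, so this vector has the form $\nu'\otimes y$, with $\nu'\ne0$ and $y\ne0$.

By (5), $\nu'\nu\ne0$. Replacing $\nu$ by $\nu'\nu$ increases none of the dimensions in the sum above. It strictly decreases the $j$-th one, since $\nu'y=0$. This contradicts minimality, so (C2) holds.

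In both characteristics we have constructed a configuration of every length, contrary to Proposition 3.5. This proves Proposition 4.1, and hence Theorem 1. ∎

## 5. Applications

A nonzero element of $K[\mathrm{PSL}_n(A)]$ lifts to a combination of pairwise non-proportional matrices. So Theorem 1, with $\Gamma=\mathrm{SL}_n(A)$, applies to the preimage of any nonzero ideal.

### 5.1. Number rings

Let $A$ be a localization of the ring of integers of a number field. We use the theorem of Carter, Keller and Paige [CK, Mor]. It states that, for $n\ge3$, the elementary matrices generate a subgroup of finite index of $\mathrm{SL}_n(A)$, every element of which is a product of a bounded number of them.

**Lemma 5.1.** *For a nonzero ideal $\mathfrak q$ and any $N$, the quotient of the additive group algebra $K[A]$ by the ideal generated by $\mathrm{Aug}(\mathfrak q)^N$ is finite-dimensional.*

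*Proof.* The group $\mathfrak q$ is torsion-free of finite rank, so $\mathrm{Aug}(\mathfrak q)/\mathrm{Aug}(\mathfrak q)^2\simeq\mathfrak q\otimes_{\mathbb Z}K$ is finite-dimensional. Each $\mathrm{Aug}(\mathfrak q)^i/\mathrm{Aug}(\mathfrak q)^{i+1}$ is a quotient of a tensor power of this space. Finally, $A/\mathfrak q$ is finite. ∎

*Proof of Theorem 2.* By Theorem 1 and Lemma 5.1, each group $E_{ij}(A)$ spans a finite-dimensional subspace modulo the given ideal. By bounded generation, the quotient algebra is a finite sum of translates of finite products of these subspaces. ∎

### 5.2. Unequal characteristics

*Proof of Theorem 3.* Suppose that $A$ contains a field of characteristic different from that of $K$. Let $I$ be a nonzero ideal, and take $\mathfrak q$ and $N$ from Theorem 1. We claim that $u-1\in I$ for every $u\in E_{ij}(\mathfrak q)$.

If $\operatorname{char}A=p>0$, then $u^p=1$. The greatest common divisor of $X^p-1$ and $(X-1)^N$ in $K[X]$ is $X-1$, which proves the claim.

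Otherwise $\mathbb Q\subset A$ and $\operatorname{char}K=\ell>0$. Write $u=u_0^{\ell^e}$, with $u_0\in E_{ij}(\mathfrak q)$ and $\ell^e\ge N$. Then $u-1=(u_0-1)^{\ell^e}\in I$.

The claim proves the first assertion. If $A=k$ is a field, then $\mathfrak q=k$. The elementary matrices generate $\mathrm{SL}_n(k)$, so $I$ contains the augmentation ideal, which has codimension one.

Conversely, suppose that $\operatorname{char}k=\operatorname{char}K$. Then conjugation defines a nontrivial representation on $M_n(k)\otimes_{\mathbb Z}K$. The action of $e_{12}(\xi)$ is polynomial of degree at most two in $\xi$, so the annihilator contains every product $\prod_{i=1}^3(e_{12}(\xi_i)-1)$. Such a product is nonzero for suitable $\xi_i$. The annihilator is thus a nonzero proper ideal distinct from the augmentation ideal. ∎

### 5.3. Generic representations

A functor is *Hom-polynomial* if it induces polynomial functions on all groups of morphisms. We use the following result of [DT, §7.3]. If $A$ has no finite quotient of the same characteristic as $K$, every Hom-polynomial functor generated by its values on finitely many objects is polynomial.

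*Proof of Theorem 4.* Apply Theorem 1 to the annihilator of $F(A^n)$ in $K[\mathrm{GL}_n(A)]$. Let $\mathfrak Q\subset K[A]$ be the ideal generated by $\mathrm{Aug}(\mathfrak q)^{rN}$, and put
$$g(\xi)=\prod_{i=1}^re_{r+i,i}(\xi).$$
The $r$ root groups in this product commute. The algebra homomorphism $[\xi]\mapsto F(g(\xi))$ therefore kills $\mathfrak Q$.

For $\phi,\psi:A^r\to A^m$, the map $\phi+\xi\psi$ is the composite
$$A^r\hookrightarrow A^n\xrightarrow{\ g(\xi)\ }A^n\xrightarrow{(\phi,\psi,0)}A^m.$$
So the linear map $[\xi]\mapsto F(\phi+\xi\psi)$ also kills $\mathfrak Q$. Applying this to each matrix coordinate, we find that the map
$$K[\mathrm{Hom}(A^r,A^m)]=K[A]^{\otimes rm}\longrightarrow\mathrm{Hom}_K(F(A^r),F(A^m))$$
factors through $(K[A]/\mathfrak Q)^{\otimes rm}$.

In the second case of the theorem, this tensor power is finite-dimensional by Lemma 5.1. As $F$ is generated by finitely many elements of $F(A^r)$, each $F(A^m)$ is finite-dimensional.

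In the first case, $\mathfrak q=A$. Then $F$ is polynomial on $\mathrm{Hom}(A^r,A^m)$, say of degree at most $e_m$. For any $\beta:A^r\to A^{m'}$, the function $\alpha\mapsto F(\alpha)F(\beta)$ on $\mathrm{Hom}(A^{m'},A^m)$ has degree at most $e_m$. The images of the maps $F(\beta)$ span $F(A^{m'})$, so $F$ is Hom-polynomial. An infinite field has no nonzero finite quotient, and the quoted result shows that $F$ is polynomial. ∎

## References

[BE] C. J. B. Brookes and D. M. Evans, *Augmentation modules for affine groups*, Math. Proc. Cambridge Philos. Soc. 130 (2001), 287–294.

[Bek] B. Bekka, *Operator-algebraic superrigidity for $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$*, Invent. Math. 169 (2007), 401–425.

[Ber] G. M. Bergman, *The logarithmic limit-set of an algebraic variety*, Trans. Amer. Math. Soc. 157 (1971), 459–469.

[BH] R. Boutonnet and C. Houdayer, *Stationary characters on lattices of semisimple Lie groups*, Publ. Math. IHÉS 133 (2021), 1–46.

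[BHPS] K. Bonvallet, B. Hartley, D. S. Passman and M. K. Smith, *Group rings with simple augmentation ideals*, Proc. Amer. Math. Soc. 56 (1976), 79–82.

[BT] A. Borel and J. Tits, *Homomorphismes « abstraits » de groupes algébriques simples*, Ann. of Math. 97 (1973), 499–571.

[CK] D. Carter and G. Keller, *Bounded elementary generation of $\mathrm{SL}_n(\mathcal O)$*, Amer. J. Math. 105 (1983), 673–687.

[DT] A. Djament and A. Touzé, *Sur la structure des représentations génériques des groupes linéaires infinis*, arXiv preprint, December 2024.

[DTV] A. Djament, A. Touzé and C. Vespa, *Décompositions à la Steinberg sur une catégorie additive*, Ann. Sci. Éc. Norm. Supér. 56 (2023), 427–516.

[HZ] B. Hartley and A. E. Zalesskii, *On simple periodic linear groups: dense subgroups, permutation representations, and induced modules*, Israel J. Math. 82 (1993), 299–327.

[Mar] G. A. Margulis, *Discrete subgroups of semisimple Lie groups*, Springer, 1991.

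[Men] J. Mennicke, *Finite factor groups of the unimodular group*, Ann. of Math. 81 (1965), 31–37.

[Mor] D. W. Morris, *Bounded generation of $\mathrm{SL}(n,A)$ (after D. Carter, G. Keller, and E. Paige)*, New York J. Math. 13 (2007), 383–421.

[Mrt] W. S. Martindale, *Prime rings satisfying a generalized polynomial identity*, J. Algebra 12 (1969), 576–584.

[PS] A. Putman and A. Snowden, *The Steinberg representation is irreducible*, Duke Math. J. 172 (2023), 775–808.

[Rap] I. A. Rapinchuk, *On linear representations of Chevalley groups over commutative rings*, arXiv:1005.0422.

[Sze] L. Székelyhidi, *Convolution type functional equations on topological abelian groups*, World Scientific, 1991.

[Zal] A. E. Zalesskii, *Group rings of simple locally finite groups*, in *Finite and locally finite groups*, Kluwer, 1995, 219–246.
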